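\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Dy}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dn}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Mono}{\textsc{Mono}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bs}{\boldsymbol{s}}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\bH}{\boldsymbol{H}}

\title{Majorities with Random Tie-Breaking:\\ A Simple Lower Bound for Testing Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

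\begin{document}
\maketitle

\begin{abstract}
We give a short proof that two-sided, adaptive algorithms need $\Omega(\sqrt n/\log n)$ queries to decide whether a function $f:\{0,1\}^n\to\{0,1\}$ is monotone or $\eps_0$-far from monotone, where $\eps_0>0$ is an absolute constant. This implies the $\Omega(n^{1/3}/\log^2 n)$ bound of Chen, Waingarten and Xie \cite{CWX17}. It also strengthens the $\Omega(n^{1/2-c})$ bound of Chen, Chen, Cui, Pires and Stockwell \cite{CCCPS25}, and it is optimal up to a polylogarithmic factor.

The hard functions are read-once trees of majority gates placed on top of random $\sqrt n$-bit majorities whose ties are broken at random. Their distance to monotonicity is bounded by an elementary recursion, and adaptivity is handled by a union bound.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

A property tester looks at a few positions of a very large object and must tell whether the object has some property or would need many changes to acquire it. Monotonicity of Boolean functions, first considered by Goldreich et al.\ \cite{GGLRS00}, is among the oldest examples. Write $x\preceq y$ when $x_k\le y_k$ for all $k$. A function $f:\{0,1\}^n\to\{0,1\}$ is \emph{monotone} if $x\preceq y$ implies $f(x)\le f(y)$. It is \emph{$\eps$-far from monotone} if it differs from each monotone function on more than $\eps 2^n$ inputs. The question is how many queries a randomized algorithm needs for the following problem.
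\begin{quote}
\emph{The algorithm may query the values of an unknown $f:\{0,1\}^n\to\{0,1\}$. It must accept monotone functions and reject functions that are $\eps$-far from monotone, erring with probability at most $1/3$ in either case.}
\end{quote}
We allow the algorithm to be \emph{two-sided} (it may err in both cases) and \emph{adaptive} (a query may depend on earlier answers).

\subsection{Previous work on monotonicity testing}

The first tester \cite{GGLRS00} checks $O(n/\eps)$ random edges of the hypercube. For constant $\eps$, the number of queries was lowered to $\tilde O(n^{7/8})$ by Chakrabarty and Seshadhri \cite{CS13} and to $\tilde O(n^{5/6})$ by Chen, Servedio and Tan \cite{CST14}. Khot, Minzer and Safra \cite{KMS18} then reached $\tilde O(\sqrt n/\eps^2)$. All of these testers are one-sided and non-adaptive. Lower bounds for non-adaptive testers began with Fischer et al.\ \cite{FLNRRS02} and rose to $\tilde\Omega(\sqrt n)$ in \cite{CST14,CDST15,CWX17}.

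For adaptive testers, Belovs and Blais \cite{BB16} proved an $\tilde\Omega(n^{1/4})$ bound using the random DNFs of Talagrand \cite{Tal96}. Chen, Waingarten and Xie \cite{CWX17} attached a random CNF to each term of the DNF and obtained $\Omega(n^{1/3}/\log^2 n)$, the main theorem of their paper. The closest work to ours is that of Chen, Chen, Cui, Pires and Stockwell \cite{CCCPS25}. They alternate many levels of DNFs and CNFs and obtain $\Omega(n^{1/2-c})$ for each $c>0$, at a distance $\eps_c$ that shrinks with $c$. The proofs in \cite{CWX17} and \cite{CCCPS25} both give the algorithm a stronger oracle, and then track, at each level of the construction, what it has learned about the terms and clauses.

\subsection{Our results}

We prove the following theorem from first principles.

\begin{theorem}[Monotonicity]\label{thm:main}
Let $\eps_0=1/25000$. Every two-sided, adaptive algorithm that tests whether $f:\{0,1\}^n\to\{0,1\}$ is monotone or $\eps_0$-far from monotone makes $\Omega(\sqrt n/\log n)$ queries.
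\end{theorem}

In particular, such an algorithm makes $\Omega(n^{1/3}/\log^2n)$ queries, which is Theorem~1 of \cite{CWX17}. The proof uses no Talagrand functions, no truncation and no stronger oracle, and it never conditions on the answers received by the algorithm. Figure~\ref{fig:table} compares the known bounds.

\begin{figure}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
 & Upper bound & Earlier lower bound & Theorem~\ref{thm:main}\\
\hline\hline
Non-adaptive & $\tilde O(\sqrt n)$ \cite{KMS18} & $\Omega(\sqrt n/\log^2 n)$ \cite{CWX17} & $\Omega(\sqrt n/\log n)$\\
\hline
Adaptive & $\tilde O(\sqrt n)$ \cite{KMS18} & $\Omega(n^{1/2-c})$ at distance $\eps_c$ \cite{CCCPS25} & $\Omega(\sqrt n/\log n)$\\
\hline
\end{tabular}
\caption{Two-sided monotonicity testing at a small constant distance.}\label{fig:table}
\end{figure}

\subsection{An overview of our construction for Theorem~\ref{thm:main}}

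The earlier constructions split the hypercube into cells. Their difficulty lies in limiting how far a query can move while staying in one cell. A term constrains only the $1$'s of a string and a clause only its $0$'s, so terms and clauses have to be nested.

We use a gate that constrains both at once. Choose a block $S$ of $m\approx\sqrt n$ random coordinates and output the majority of $x_S$. If there is a tie, output $h(x_S)$, where $h$ is a random table. This gate is monotone whatever $h$ is. Two strings consult the same entry of $h$ only if they agree on \emph{all} of $S$. In the no-case we break ties by $h(x_S)\oplus x_s$ instead, where $s$ is a secret coordinate.

One such gate is close to monotone, since ties have probability only $\tau\approx n^{-1/4}$. We therefore feed independent gates, all with the same $s$, into a tree of $3$-bit majorities. Each level of the tree multiplies the probability of violating a given edge in direction $s$ by about $3/2$, provided that the gates are nearly unbiased. Each level also multiplies the bias by at most $3/2$. On a typical string the bias starts at $O(\tau+\tau m/\sqrt n)$, which is $O(\tau)$ by the choice of $m$. So the violation probability becomes a constant while the bias is still small, and this takes at most $n$ blocks.

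Several ingredients come from earlier work. A majority with arbitrary tie-breaking is a slice function \cite{Ber82}. Pallavoor, Raskhodnikova and Waingarten \cite{PRW22} used the middle layer of a hidden set of coordinates as an address in a lower bound for approximating the distance to monotonicity. The noise sensitivity of recursive majority is well known \cite{MO03,OD04}. Dachman-Soled et al.\ \cite{DLMSWW09}, building on \cite{OD04}, composed slice functions with noise-sensitive monotone functions to prove hardness of learning. The single secret coordinate, masked by random bits, is taken from \cite{CCCPS25}, as is the notion of dangerous coordinates used below. Our contribution is to apply such a composition to hidden, overlapping blocks, where it yields a testing lower bound with a very short analysis.

\subsection{An overview of the proof of Theorem~\ref{thm:main}}

Two queries \emph{collide} if they agree on some block, and a coordinate is \emph{dangerous} if two colliding queries differ on it. When $s$ is not dangerous, the random tables absorb the bit $x_s$, and the answers have the same distribution in the yes-case and the no-case. It is therefore enough to show that few coordinates are dangerous.

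Fix $q$ queries. A spanning forest of their collisions already accounts for every dangerous coordinate; spanning forests play a similar role in \cite{FLNRRS02}. There are $n^{O(q)}$ possible forests with edges labeled by blocks. One that accounts for $\Omega(n)$ coordinates occurs with probability $e^{-\Omega(\sqrt n)}$. For $q$ a small multiple of $\sqrt n/\log n$, this leaves room for a further union bound over all $2^q$ leaves of a decision tree, a way of removing adaptivity that was used in \cite{BB16}.

\medskip
\noindent\textbf{Organization.} Section~\ref{sec:pre} fixes notation and Section~\ref{sec:mono} proves Theorem~\ref{thm:main}. Section~\ref{sec:disc} lists some remaining questions.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

Random objects are set in bold, and $n$ is sufficiently large throughout. We write $[n]=\{1,\dots,n\}$, $|x|$ for the number of $1$'s in $x$, and $x^{(s)}$ for $x$ with bit $s$ flipped. A \emph{block} is a tuple $(k_1,\dots,k_m)\in[n]^m$, with repetitions allowed. For such a block $S$ we let $x_S=(x_{k_1},\dots,x_{k_m})$.

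We write $\Maj$ for the majority of an odd number of bits. Thus, for even $m$ and $z\in\{0,1\}^m$, the value $\Maj(z,b)$ is $1$ if $|z|>m/2$, is $0$ if $|z|<m/2$, and is the bit $b$ if $|z|=m/2$. The \emph{recursive majority} $R_d:\{0,1\}^{3^d}\to\{0,1\}$ is computed by the complete ternary tree of height $d$ with one input at each leaf and $\Maj$ at each internal node.

\subsection{Distance to monotonicity}

Let $\dist(f,\Mono)$ be the smallest fraction of the values of $f$ that must be changed to make it monotone. An \emph{edge in direction $s$} is a pair $(x,y)$ with $x_s=0$ and $y=x^{(s)}$. It is \emph{violated} by $f$ if $f(x)=1$ and $f(y)=0$. Edges in one direction are disjoint, and a monotone function differs from $f$ at an endpoint of each violated edge. Hence:

\begin{fact}\label{fact:dist}
If $f$ violates $V$ edges in direction $s$, then $\dist(f,\Mono)\ge V/2^n$.
\end{fact}

\section{Monotonicity Lower Bound}\label{sec:mono}

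\subsection{Distributions}

Let $m$ be the largest even integer with $m\le\sqrt n$, and put
\[
\tau=\binom{m}{m/2}2^{-m}=\Theta(n^{-1/4}),\qquad \gamma_j=3\tau\cdot(3/2)^j .
\]
Let $d$ be the largest integer with $\gamma_d\le1/16$, so that $\gamma_d>1/24$. Let $K=3^d$, and note that $K\le(3/2)^{3d}\le\tau^{-3}\le n$. Draw the following objects uniformly and independently:
\begin{enumerate}
\item blocks $\bS=(\bS_1,\dots,\bS_K)$, with each $\bS_i\in[n]^m$;
\item tables $\bH=(\bh_1,\dots,\bh_K)$, with each $\bh_i:\{0,1\}^m\to\{0,1\}$;
\item a secret coordinate $\bs\in[n]$.
\end{enumerate}
Given outcomes $S,H,s$, define
\begin{align*}
f_{S,H}(x)&=R_d\big(f_1(x),\dots,f_K(x)\big), &\text{where}\quad f_i(x)&=\Maj\big(x_{S_i},\,h_i(x_{S_i})\big),\\
g_{S,H,s}(x)&=R_d\big(g_1(x),\dots,g_K(x)\big), &\text{where}\quad g_i(x)&=\Maj\big(x_{S_i},\,h_i(x_{S_i})\oplus x_s\big).
\end{align*}
Let $\Dy$ be the distribution of $\ff=f_{\bS,\bH}$, and let $\Dn$ be that of $\bg=g_{\bS,\bH,\bs}$.

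\begin{lemma}\label{lem:yes}
Each function $f_{S,H}$ is monotone.
\end{lemma}

\begin{proof}
Let $x\preceq y$. Either $x_{S_i}=y_{S_i}$, or $|y_{S_i}|\ge|x_{S_i}|+1\ge |x_{S_i}|+h_i(x_{S_i})$. In both cases $f_i(x)\le f_i(y)$. The lemma follows because $R_d$ is monotone.
\end{proof}

\begin{lemma}\label{lem:no}
With probability at least $\eps_0$, a function $\bg\sim\Dn$ is $\eps_0$-far from monotone.
\end{lemma}

\begin{proof}
Fix $\bs=s$. Call an edge $(x,y)$ in direction $s$ a \emph{middle edge} if $|x|\ge n/2-\sqrt n$ and $|y|\le n/2+\sqrt n$. We first show that $\bg$ violates any fixed middle edge $(x,y)$ with constant probability.

Consider the tree $R_d$ with the gates $\bg_1,\dots,\bg_K$ at its leaves. A node has \emph{type} $uv$ if it evaluates to $u$ on $x$ and to $v$ on $y$. The type of the $i$th leaf depends only on $(\bS_i,\bh_i)$, so the types of the nodes at any one height are independent and identically distributed. Let $a_j$, $b_j$ and $r_j$ be the probabilities that a node at height $j$ has type $00$, $11$ and $10$, respectively. The edge is violated with probability $r_d$.

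\begin{claim}\label{cl:base}
We have $a_0,b_0\ge1/2-\gamma_0$ and $r_0\ge\tau/20$.
\end{claim}

\begin{proof}
Let $p=|x|/n$ and $p'=1-|y|/n$. Both are at least $1/2-1/m$. Put $\psi(t)=\Pr[\Bin(m,t)>m/2]$. Then $\psi(1/2)=(1-\tau)/2$ and, using $t(1-t)\le1/4$,
\[
0\le\psi'(t)=\frac m2\binom m{m/2}\,t\,\big(t(1-t)\big)^{m/2-1}\le2m\tau .
\]
Hence $\psi(p),\psi(p')\ge(1-\tau)/2-2\tau\ge1/2-\gamma_0$. Since $x\preceq y$, the $i$th leaf has type $11$ whenever $|x_{\bS_i}|>m/2$, and type $00$ whenever $|y_{\bS_i}|<m/2$. Thus $b_0\ge\psi(p)$ and $a_0\ge\psi(p')$.

Next suppose that $m/2$ entries of $\bS_i$ are $1$-coordinates of $x$ and the other $m/2$ are $0$-coordinates of $y$. Then $x_{\bS_i}=y_{\bS_i}$, and this string is a tie. If also $\bh_i(x_{\bS_i})=1$, the leaf has type $10$, because $x_s=0$ and $y_s=1$. Therefore
\[
r_0\ge\frac12\binom m{m/2}(pp')^{m/2}\ge\frac\tau2\Big(1-\frac2m\Big)^m\ge\frac\tau{20},
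\]
where the last step uses $(1-2/m)^m\to e^{-2}>1/10$.
\end{proof}

\begin{claim}\label{cl:rec}
We have $r_d\ge1/2880$.
\end{claim}

\begin{proof}
A node has type $00$ whenever at least two of its children do. So $a_{j+1}\ge\phi(a_j)$ for $\phi(t)=3t^2-2t^3$, and likewise $b_{j+1}\ge\phi(b_j)$. The function $\phi$ is increasing on $[0,1]$ and satisfies $\phi(1/2-\gamma)=1/2-3\gamma/2+2\gamma^3$. By Claim~\ref{cl:base} and induction, $a_j,b_j\ge1/2-\gamma_j$ for all $j\le d$.

A node has type $10$ whenever its children have types $00$, $11$ and $10$ in some order. So for $j<d$,
\[
r_{j+1}\ge6a_jb_jr_j\ge\tfrac32\,(1-4\gamma_j)\,r_j .
\]
Since $\sum_{j<d}\gamma_j\le2\gamma_d\le1/8$, we have $\prod_{j<d}(1-4\gamma_j)\ge1/2$. It follows that $r_d\ge(3/2)^d\,\tau/40=\gamma_d/120\ge1/2880$.
\end{proof}

By Chebyshev's inequality, at least half of the $2^{n-1}$ edges in direction $s$ are middle edges. Fact~\ref{fact:dist} and Claim~\ref{cl:rec} now give
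\[
\mathbb E\big[\dist(\bg,\Mono)\big]\ge\frac14\cdot\frac1{2880}\ge2\eps_0 .
\]
As the distance is at most $1$, it exceeds $\eps_0$ with probability at least $\eps_0$.
\end{proof}

From now on let $\delta=\eps_0/4$ and $q=\lfloor\delta\sqrt n/(4\ln n)\rfloor$. What remains is to show that $q$ queries cannot separate the two distributions.

\begin{lemma}\label{lem:main}
Every deterministic algorithm $B$ that makes at most $q$ queries satisfies
\[
\Pr_{\ff\sim\Dy}[B\text{ accepts }\ff]\le\Pr_{\bg\sim\Dn}[B\text{ accepts }\bg]+\delta+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:main}]
Repeat a given tester a constant number of times and take the majority answer, so that its error is at most $\delta$. By Lemma~\ref{lem:yes} the new tester accepts $\ff$ with probability at least $1-\delta$. By Lemma~\ref{lem:no} it rejects $\bg$ with probability at least $\eps_0(1-\delta)\ge3\delta$. Its two acceptance probabilities thus differ by at least $2\delta$, and this remains true for some fixing of its coins. By Lemma~\ref{lem:main} it makes more than $q$ queries, so the original tester makes $\Omega(q)=\Omega(\sqrt n/\log n)$.
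\end{proof}

\subsection{Collisions and good leaves}

View $B$ as a binary decision tree of depth at most $q$. For a leaf $\ell$, let $Q_\ell$ be the set of strings queried on the path to $\ell$. This set is determined by the tree alone, and whether a function reaches $\ell$ depends only on its values on $Q_\ell$.

\begin{definition}
Fix blocks $S=(S_1,\dots,S_K)$. Strings $x$ and $y$ \emph{collide at $i$} if $x_{S_i}=y_{S_i}$. The \emph{dangerous set} of a leaf $\ell$ is
\[
D_S(\ell)=\big\{k\in[n]:\ x_k\ne y_k\text{ for some }x,y\in Q_\ell\text{ that collide at some }i\in[K]\big\}.
\]
The leaf is \emph{good} for $S$ if $|D_S(\ell)|\le\delta n$, and \emph{bad} for $S$ otherwise.
\end{definition}

The next two lemmas are proved in Sections~\ref{sec:good} and~\ref{sec:bad}.

\begin{lemma}[Bad leaves are rare]\label{lem:bad}
With probability $1-o(1)$ over $\bS$, no leaf of $B$ is bad for $\bS$.
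\end{lemma}

\begin{lemma}[Good leaves]\label{lem:good}
If $\ell$ is good for $S$, then
\[
\Pr_{\bH,\bs}[g_{S,\bH,\bs}\text{ reaches }\ell]\ge(1-\delta)\cdot\Pr_{\bH}[f_{S,\bH}\text{ reaches }\ell].
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:main} assuming Lemmas~\ref{lem:bad} and~\ref{lem:good}]
Fix an $S$ for which no leaf is bad. Summing Lemma~\ref{lem:good} over the accepting leaves gives
\[
\Pr_{\bH}[B\text{ accepts }f_{S,\bH}]\le\Pr_{\bH,\bs}[B\text{ accepts }g_{S,\bH,\bs}]+\delta .
\]
Now average over $\bS$. By Lemma~\ref{lem:bad}, all other choices of $S$ contribute $o(1)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:good} for good leaves}\label{sec:good}

Fix $s\notin D_S(\ell)$. For each $i\in[K]$ and $z\in\{0,1\}^m$, the strings $x\in Q_\ell$ with $x_{S_i}=z$ all have the same bit $x_s$. Call this bit $c_i(z)$, and set $c_i(z)=0$ if there is no such string. Given tables $H=(h_i)$, let $H'=(h_i\oplus c_i)$. Then
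\[
g_{S,H,s}(x)=f_{S,H'}(x)\qquad\text{for all }x\in Q_\ell .
\]
The functions $c_i$ do not depend on $H$, so $H\mapsto H'$ is a bijection. Hence $g_{S,\bH,s}$ and $f_{S,\bH}$ reach $\ell$ with equal probability. The lemma follows because $\bs\notin D_S(\ell)$ with probability at least $1-\delta$. \qed

\subsection{Proof of Lemma~\ref{lem:bad} for bad leaves}\label{sec:bad}

Fix a leaf $\ell$. We may assume that $Q_\ell\neq\emptyset$, since otherwise $\ell$ is never bad. A \emph{witness} is a sequence $W$ of $q$ triples $(x,y,i)\in Q_\ell\times Q_\ell\times[K]$. There are at most $(q^2K)^q$ witnesses. For $i\in[K]$ put
\[
\Delta_i(W)=\big\{k\in[n]:\ x_k\ne y_k\text{ for some }x,y\text{ with }(x,y,i)\text{ in }W\big\},
\]
and let $\Delta(W)=\bigcup_i\Delta_i(W)$. We say that $S$ \emph{realizes} $W$ if $x$ and $y$ collide at $i$ for every triple $(x,y,i)$ in $W$. This happens exactly when, for each $i$, no entry of $S_i$ lies in $\Delta_i(W)$. All entries of all blocks are independent and uniform, so
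\begin{equation}\label{eq:realize}
\Pr_{\bS}[\bS\text{ realizes }W]=\prod_{i\in[K]}\Big(1-\frac{|\Delta_i(W)|}{n}\Big)^m\le\exp\Big(-\frac{m\,|\Delta(W)|}{n}\Big).
\end{equation}

We claim that every $S$ realizes a witness $W$ with $D_S(\ell)\subseteq\Delta(W)$. Form the graph on $Q_\ell$ whose edges are the colliding pairs, and take a spanning tree of each component. This forest has fewer than $q$ edges. Record each edge $\{x,y\}$ as a triple $(x,y,i)$ such that $x$ and $y$ collide at $i$, and pad the sequence to length $q$ with triples of the form $(x,x,1)$. Then $S$ realizes the resulting $W$. If two colliding strings differ at $k$, then so do the endpoints of some edge on the forest path between them, and hence $k\in\Delta(W)$. This proves the claim.

So if $\ell$ is bad for $S$, then $S$ realizes a witness with $|\Delta(W)|>\delta n$. By (\ref{eq:realize}) and a union bound over the leaves (at most $2^q$) and their witnesses, the probability that some leaf is bad is at most
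\[
2^q\,(q^2K)^q\,e^{-\delta m}\le n^{2q}\,e^{-\delta m}\le e^{\delta\sqrt n/2-\delta(\sqrt n-2)}=o(1).
\]
Here we used $2q^2\le n$, $K\le n$ and $m\ge\sqrt n-2$. This proves the lemma, and with it Theorem~\ref{thm:main}. \qed

\section{Discussion and Open Problems}\label{sec:disc}

It was conjectured in \cite{CWX17} that adaptive monotonicity testers have no advantage over non-adaptive ones. Theorem~\ref{thm:main} and the tester of \cite{KMS18} confirm this up to a polylogarithmic factor, for every constant $\eps\le\eps_0$. The factor $\log n$ that we lose comes from counting witnesses, and we do not know whether $\Omega(\sqrt n)$ queries are necessary. We have not studied the dependence on $\eps$.

The paper \cite{CWX17} also contains separate lower bounds for testing unateness, which we do not reprove. It would be interesting to know whether random tie-breaking simplifies or improves those as well.

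\end{document}
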